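\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Strong uniqueness for complete mean curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Mean curvature flow, strong uniqueness, maximum principle}
\subjclass[2020]{53E10, 35B50}

\begin{document}

\begin{abstract}
We prove uniqueness theorems for the mean curvature flow in which the competing solution is only assumed to be smooth and intrinsically complete. It need not be proper or embedded, and its curvature is unrestricted. In every dimension and codimension, a complete solution starting from a plane is static. More generally, an embedded solution whose normal injectivity radius decays at most like the inverse of the distance is the only complete solution with its initial value. For curves, bounded curvature of one of the two solutions is enough. The main tool is a maximum principle valid on every complete solution whose initial area has at most Gaussian growth.
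\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Tychonoff's example shows that a solution of the heat equation on a noncompact space is not determined by its initial value, unless its growth is restricted. For a geometric evolution one may hope that completeness of the evolving metric can replace every such restriction. This property is known as \emph{strong uniqueness}. For the Ricci flow it was established by Chen \cite{Chen} for natural classes of initial metrics in dimensions two and three, and by Topping \cite{Top} on all surfaces. Chen asked whether a complete Ricci flow starting from Euclidean space is static in every dimension, and Huang and Peng \cite{HP} have recently shown that it is. Here we consider the same problem for the mean curvature flow.

Let $N$ be a complete connected Riemannian manifold of dimension $m$, and let $M$ be a connected manifold without boundary of dimension $n<m$. A \emph{solution} of the mean curvature flow is a smooth map $X:M\times[0,T]\to N$ such that each $X_t=X(\cdot,t)$ is an immersion and
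\begin{equation}\label{mcf}
\partial_tX=H,
\end{equation}
where $H$ is the trace of the second fundamental form $A$. We write $g_t$ and $\mu_t$ for the induced metric and measure, and we call $X$ \emph{complete} if every $g_t$ is complete. A proper immersion is complete, but the converse is false.

Chen and Yin \cite[Theorem 1.1]{CY} proved that, when $N$ has bounded geometry, two complete solutions with the same initial value coincide if both have bounded second fundamental form. Lee and Ma \cite{LM} weakened the bound to growth conditions, again imposed on both solutions. In \cite[Theorem 1.3]{CY} the curvature bound is removed, for a short time and for uniformly graphical initial data of bounded curvature, but both solutions are required to be properly embedded. Properness is also built into the results of Chou and Zhu \cite{CZ} and Bajuk \cite{Baj} for curves, and of Daskalopoulos and S\'aez \cite{DS} for entire graphs; see also \cite{Pea}. To our knowledge, uniqueness among all complete solutions was not known for any noncompact initial submanifold of Euclidean space, not even a plane.

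The obstacle is the lack of a maximum principle. On a complete Ricci flow the intrinsic distance provides cutoff functions, because the Ricci term in the Laplacian comparison cancels against the variation of the metric. For \eqref{mcf} in $\R^m$ the Gauss equation gives instead
\[
\tfrac12\partial_tg_{ij}+R_{ij}=-\sum_k\langle A_{ik},A_{jk}\rangle,
\]
which has the wrong sign. One therefore localizes with ambient functions, as in \cite{EH,Ma}, and this is where properness enters. The difficulty is real: the bounded complete minimal surfaces of Nadirashvili \cite{Nad} are static complete solutions which violate the comparison with shrinking spheres. We show that such behaviour cannot develop from initial data of moderate area growth. The simplest consequence is

\begin{theorem}\label{thmA}
A complete solution of the mean curvature flow which starts from an affine subspace of $\R^m$ is static.
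\end{theorem}

For the general statement, fix $o\in N$ and put $r=\dist(o,\cdot)$. The \emph{normal injectivity radius} of a properly embedded submanifold $\Sigma\subset N$ at $y\in\Sigma$ is
\[
i_\Sigma(y)=\sup\bigl\{s\ge0:\ \dist(\exp_yv,\Sigma)=|v|\ \text{ for all }v\in T_y^\perp\Sigma\text{ with }|v|\le s\bigr\}.
\]

\begin{theorem}\label{thmB}
Let $N$ be complete with bounded sectional curvature. Let $Y:M\times[0,T]\to N$ be a solution such that each $Y_t$ is a proper embedding, with image $\Sigma_t$, and suppose that for some $c>0$
\begin{equation}\label{tube}
i_{\Sigma_t}(y)\ge\frac{c}{1+r(y)}\qquad\text{for all }t\in[0,T],\ y\in\Sigma_t .
\end{equation}
If $X:M\times[0,T]\to N$ is a complete solution and $X_0=Y_0$, then $X=Y$.
\end{theorem}

Condition \eqref{tube} allows the curvature of $Y$ to grow linearly. When this curvature is bounded, it is enough to control the initial submanifold.

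\begin{cor}\label{corC}
Let $N$ be complete with bounded sectional curvature and positive injectivity radius. Let $Y:M\times[0,T]\to N$ be a solution with bounded second fundamental form, such that $Y_0$ is a proper embedding whose normal injectivity radius has a positive lower bound. There is $T_1>0$, depending only on $m$ and on these four bounds, such that every complete solution on $[0,T]$ with initial value $Y_0$ agrees with $Y$ for $t\le\min\{T,T_1\}$.
\end{cor}

The lower bound on $i_{\Sigma_0}$ plays the role of the uniform graph condition of \cite[Theorem 1.3]{CY}. For curves in Euclidean space it can be dropped, together with properness and embeddedness of the initial value.

\begin{theorem}\label{thmD}
Let $n=1$ and let $X,Y:M\times[0,T]\to\R^m$ be complete solutions with $X_0=Y_0$. If $Y$ has bounded curvature, then $X=Y$.
\end{theorem}

\begin{rem}
We do not know whether Theorem \ref{thmD} holds for $n\ge2$. In those dimensions our results leave open the case of general immersed initial data of bounded curvature.
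\end{rem}

The proofs rest on an elementary property of the trajectories of \eqref{mcf}. Since $\partial_t\,d\mu_t=-|H|^2d\mu_t$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{compress}
\frac{d\mu_t}{d\mu_0}(p)=\exp\Bigl(-\int_0^t|H(p,s)|^2\,ds\Bigr)\le\exp\Bigl(-\frac{\ell(p,t)^2}{t}\Bigr),
\end{equation}
where $\ell(p,t)$ is the length of the path $X(p,\cdot)|_{[0,t]}$. Thus whatever arrives from far away carries very little area, and no integration by parts is needed to see it. Once the area is under control, completeness allows us to integrate by parts on almost every time slice. It matters here that, as in \cite{CY,LM}, solutions move in the normal direction and are smooth up to $t=0$.

Section \ref{sec2} constructs a barrier which vanishes exactly on the solution $Y$. Section \ref{sec3} contains the maximum principle (Theorem \ref{thmMP}), which needs no curvature assumption on the solution or on $N$. The uniqueness results are proved in Section \ref{sec4}. In Section \ref{sec5} we extend Huisken's monotonicity formula to complete solutions and discuss the hypotheses.

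\section{Geometry of the tube around a solution}\label{sec2}

In this section the sectional curvature of $N$ is at most $K_0$ in absolute value. We denote by $D$ the connection of $N$, and by $\tr_S$ the trace over an $n$-dimensional subspace $S$ of a tangent space of $N$.

If $v$ is normal to a submanifold $\Sigma$ at $y$, we define $A_v$ on $T_y\Sigma$ by $\langle A_ve,e'\rangle=\langle A(e,e'),v\rangle$. We identify the tangent space of the normal bundle at $v$ with $T_yN=T_y\Sigma\oplus T_y^\perp\Sigma$ by means of the normal connection. We identify $T_{\exp_yv}N$ with the same space by parallel transport.

\begin{lemma}\label{lemJacobi}
There are $\eps_0\in(0,\frac12)$ and $C_0>0$, depending only on $m$ and $K_0$, with the following property. Let $\Sigma$ be a properly embedded $n$-dimensional submanifold, let $0<s\le1$, and suppose that $i_\Sigma\ge s$ near $y\in\Sigma$. Then $|A(y)|\le C_0/s$. Moreover, if $v\in T^\perp_y\Sigma$ and $|v|\le\eps_0s$, then:
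\begin{enumerate}
\item[i)] the differential of the normal exponential map at $v$ differs from the identity by at most $\frac12$ in operator norm;
\item[ii)] the function $\eta=\frac12\dist(\cdot,\Sigma)^2$ is smooth near $x=\exp_yv$, and for every $n$-plane $S\subset T_xN$
\begin{equation}\label{hess}
|D^2\eta(x)|\le C_0,\qquad \tr_SD^2\eta(x)\ge-\langle H(y),v\rangle-C_0\frac{|v|^2}{s^2}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu$ be a unit normal vector and $e$ a unit tangent vector at $y$. The geodesic $\sigma\mapsto\exp_y(\sigma\nu)$, $0\le\sigma\le s$, is a shortest path from $\Sigma$ to its endpoint. The second variation formula, applied to $(1-\sigma/s)$ times the parallel extension of $e$, yields
\[
\langle A(e,e),\nu\rangle\le\frac1s+\frac{K_0s}{3}.
\]
Since $\nu$ can be replaced by $-\nu$, this bounds $|A(y)|$. For $\eps_0$ small we then have $\|A_v\|\le\frac14$.

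Let $\gamma(\sigma)=\exp_y(\sigma v)$, $0\le\sigma\le1$. The differential of the normal exponential map sends $e+z\in T_y\Sigma\oplus T^\perp_y\Sigma$ to $V(1)$, where $V$ is the Jacobi field along $\gamma$ with $V(0)=e$ and $V'(0)=-A_ve+z$. From $|V''|\le C|v|^2|V|$ we obtain
\[
V(1)=(I-A_v)e+z+O(|v|^2)|e+z|,\qquad V'(1)=-A_ve+z+O(|v|^2)|e+z|.
\]
This proves i) for $\eps_0$ small.

All normal vectors close to $v$ realize the distance to $\Sigma$, so $\eta$ is smooth near $x$ by the inverse function theorem. Its gradient at $x$ is $\gamma'(1)$, and its Hessian maps $V(1)$ to $V'(1)$. Hence
\[
D^2\eta(x)=(-A_v)\oplus I+O(|v|^2/s^2).
\]
The $n$ smallest eigenvalues of $(-A_v)\oplus I$ are those of $-A_v$, and their sum is $-\langle H,v\rangle$. This gives \eqref{hess}.
\end{proof}

If $|v|<i_\Sigma(y)$, then $\gamma$ is the only shortest geodesic from $\Sigma$ to $\exp_yv$, because it remains minimizing beyond that point. In particular the normal exponential map is injective on the set of such vectors. From now on we assume, as we may, that $c\le1$ in \eqref{tube}.

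\begin{lemma}\label{lemArea}
Let $Y$ be as in Theorem \ref{thmB}. Then $d(x,t)=\dist(x,\Sigma_t)$ is continuous on $N\times[0,T]$, and $\int_{\Sigma_t}e^{-r^2}<\infty$ for every $t$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemJacobi}, $|H|\le C(1+r)$ along $Y$. By Gronwall's inequality, the trajectories of $Y$ which meet a given ball have uniformly bounded speed on $[0,T]$. Therefore $d$ is locally Lipschitz.

Next let $R\ge1$ and $s=c/(2+R)$. On the normal vectors of length less than $\eps_0s$ based in $\Sigma_t\cap B_R(o)$, the exponential map is injective and has Jacobian at least $2^{-m}$. Volume comparison now gives
\[
\operatorname{Area}\bigl(\Sigma_t\cap B_R(o)\bigr)\le C(2+R)^{m-n}\operatorname{Vol}B_{R+1}(o)\le Ce^{CR}.\qedhere
\]
\end{proof}

The use of the squared distance as a barrier in arbitrary codimension goes back to Ambrosio and Soner \cite{AS}. A truncated version appears in the inclusion principle for Brakke flows, see \cite[Theorem 3.1]{Laux}. We truncate at a scale which depends on the point.

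\begin{proposition}\label{propBarrier}
Let $Y$ be as in Theorem \ref{thmB}. There are a constant $K\ge0$ and a smooth function $f\ge0$ on $N\times[0,T]$ such that $f(\cdot,t)$ vanishes exactly on $\Sigma_t$, the quantities $f$, $\partial_tf$, $Df$, $D^2f$ are bounded, and
\begin{equation}\label{sub}
\partial_tf-\tr_SD^2f\le K(1+r^2)f\qquad\text{for every $n$-plane }S.
\end{equation}
Moreover, there is a smooth map $\pi$ with values in $M$, defined on an open neighbourhood of $\{f=0\}$, such that $\pi(Y(p,t),t)=p$.
\end{proposition}

\begin{proof}
A complete manifold of bounded sectional curvature carries a smooth function $\rho$ with
\[
1+r\le\rho\le C(1+r),\qquad |D\rho|+|D^2\rho|\le C,
\]
see \cite{Tam}. Set
\[
\delta=\frac{\eps_0c}{3\rho},\qquad \eta=\tfrac12d^2,\qquad U=\{(x,t):d(x,t)<\delta(x)\}.
\]
Let $(x,t)\in U$, and write $x=\exp_yv$ with $y=Y(p,t)$ and $|v|=d(x,t)$. Near $y$ we have $1+r<3\rho(x)$, so Lemma \ref{lemJacobi} applies with $s=c/(3\rho(x))$. The map $(v,t)\mapsto(\exp v,t)$ is a local diffeomorphism there, and by \eqref{tube} nearby normal vectors at nearby times realize the distance. Hence $\eta$ and $\pi(x,t)=p$ are smooth on $U$.

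The first variation formula and \eqref{mcf} give $\partial_t\eta(x,t)=-\langle H(y),v\rangle$. Together with \eqref{hess}, this shows that on $U$
\begin{equation}\label{eta}
\partial_t\eta-\tr_SD^2\eta\le C\rho^2\eta,\qquad |D\eta|\le\delta,\qquad|\partial_t\eta|+|D^2\eta|\le C.
\end{equation}

Choose a smooth nondecreasing function $\phi$ on $[0,\infty)$ which is the identity on $[0,\frac18]$ and is constant on $[\frac14,\infty)$. Put
\[
f=\delta^2\phi(\eta/\delta^2).
\]
Since $\eta$ is continuous and $U=\{\eta<\delta^2/2\}$, the function $f$ is smooth on $N\times[0,T]$. The bounds on $f$ and its derivatives follow from \eqref{eta} and $|D\delta|+|D^2\delta|\le C\delta$. Where $\eta<\delta^2/8$ we have $f=\eta$, and \eqref{sub} follows from \eqref{eta}. Elsewhere $f\ge\delta^2/8$, so $(1+r^2)f$ has a positive lower bound, while the left side of \eqref{sub} is bounded. Thus \eqref{sub} holds everywhere for $K$ large.
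\end{proof}

The last result of this section will reduce Corollary \ref{corC} to Theorem \ref{thmB}.

\begin{lemma}\label{lemPersist}
In the setting of Corollary \ref{corC} there is $s>0$, depending only on $m$ and the four bounds, such that for $t\le\min\{s,T\}$ the map $Y_t$ is a proper embedding and $i_{\Sigma_t}\ge s$.
\end{lemma}

\begin{proof}
All constants depend only on the stated data, and $s<1$ is taken smaller than the injectivity radius of $N$. We have $\dist(Y_t(p),Y_0(p))\le Ct$, so $Y_t$ is proper. Also $e^{-Ct}g_0\le g_t\le e^{Ct}g_0$.

We claim that, if $s$ is small, $t\le s$ and $x\in N$, then $h=\frac12\dist(x,Y_t(\cdot))^2$ has at most one critical point in $\{h\le s^2/2\}$. Suppose that $p\ne q$ are two such points. Then $Y_0(p)$ and $Y_0(q)$ are joined in $N$ by a geodesic of length at most $Cs$. For small $s$, Lemma \ref{lemJacobi} i) shows that the nearest point projection onto $\Sigma_0$ is smooth along this geodesic, with differential of norm at most $2$. Hence $p$ and $q$ are joined by a unit speed $g_t$-geodesic $\sigma$ of length at most $Cs$. The curve $Y_t\circ\sigma$ stays in $B_{Cs}(x)$, so by Hessian comparison
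\[
(h\circ\sigma)''\ge\tfrac12-Cs\sup|A|>0
\]
for small $s$. But $(h\circ\sigma)'$ vanishes at both endpoints, a contradiction.

Taking $x=Y_t(p)$ in the claim shows that $Y_t$ is injective. Taking $x=\exp v$, with $v$ normal at $Y_t(p)$ and $|v|\le s$, shows that $p$ is the minimum point of $h$. Thus $\dist(x,\Sigma_t)=|v|$.
\end{proof}

\section{Analytic results on complete solutions}\label{sec3}

Here $N$ is any complete Riemannian manifold. Functions on $N\times[0,T]$ are regarded as functions on $M\times[0,T]$ by composition with $X$. The symbols $\nabla$, $\diver$, $\Delta$ refer to $g_t$, and we write $J=d\mu_t/d\mu_0$, so that $\partial_tJ=-|H|^2J$.

The first estimate is an integrated form of \eqref{compress}. It does not require completeness.

\begin{lemma}\label{lemWeight}
Let $X$ be a solution on $[0,\tau]$. Let $a\in C^1([0,\tau])$ be positive with $a'\ge2a^2$, and put $w=e^{-a(t)(1+r^2)}$. Then for $0\le t\le\tau$
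\begin{equation}\label{weight}
\int_Mw\,d\mu_t+\int_0^t\!\!\int_M\Bigl(\tfrac12|H|^2+(a'-2a^2)(1+r^2)\Bigr)w\,d\mu_s\,ds\le\int_Mw\,d\mu_0 .
\end{equation}
\end{lemma}

\begin{proof}
For fixed $p\in M$, the function $r(X(p,\cdot))$ is Lipschitz and its derivative is at most $|H|$ in absolute value. Hence, for almost every time,
\begin{equation}\label{wJ}
\partial_t(wJ)\le\bigl(-a'(1+r^2)+2ar|H|-|H|^2\bigr)wJ .
\end{equation}
Insert $2ar|H|\le2a^2r^2+\frac12|H|^2$ and integrate in time. The result is an inequality between nonnegative functions of $p$. Integrating it with respect to $\mu_0$ gives \eqref{weight}, by Tonelli's theorem.
\end{proof}

Completeness is used through Gaffney's divergence theorem \cite{Gaf}: if $Z$ is a locally Lipschitz vector field on a complete Riemannian manifold, then
\begin{equation}\label{gaffney}
|Z|,\ \diver Z\in L^1\quad\Longrightarrow\quad\int\diver Z=0 .
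\end{equation}
Indeed, there are compactly supported Lipschitz functions $0\le\chi_j\uparrow1$ with $|\nabla\chi_j|\le1/j$, and $|\int\chi_j\diver Z|\le\frac1j\int|Z|$.

Gaussian weights are a familiar device in noncompact maximum principles, see for instance \cite[Theorem 4.3]{EH}. That result assumes control of the volume growth and of $\partial_tg$ at all times. Below, the only growth assumption on the solution concerns the initial time.

\begin{theorem}\label{thmMP}
Let $X:M\times[0,T]\to N$ be a complete solution such that
\begin{equation}\label{gauss}
\int_Me^{-a_0r^2}d\mu_0<\infty
\end{equation}
for some $a_0>0$. Let $f$ be smooth on $N\times[0,T]$, with $f$, $\partial_tf$, $Df$, $D^2f$ bounded, and suppose that \eqref{sub} holds on $\{f>0\}$ for some $K\ge0$. If $f(X(p,0),0)\le0$ for all $p$, then
\[
f(X(p,t),t)\le0\qquad\text{for all }p\in M,\ 0\le t\le\min\{\tau,T\},
\]
where $\tau>0$ depends only on $a_0$ and $K$.
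\end{theorem}

\begin{proof}
Choose $\tau$ so that the solution of
\[
a'=3a^2+2K,\qquad a(0)=a_0,
\]
exists on $[0,\tau]$, and then replace $\tau$ by $\min\{\tau,T\}$. Let $w$ be the corresponding weight. Since $a'-2a^2\ge a_0^2$, Lemma \ref{lemWeight} and \eqref{gauss} give
\begin{equation}\label{integrable}
\int_0^\tau\!\!\int_M\bigl(1+r^2+|H|^2\bigr)w\,d\mu_t\,dt<\infty .
\end{equation}

Put $F(p,t)=f(X(p,t),t)$ and $u=\max\{F,0\}$. With $S$ the tangent plane of $X_t$, we have
\[
\partial_tF=\partial_tf+\langle Df,H\rangle,\qquad\Delta F=\tr_SD^2f+\langle Df,H\rangle .
\]
Thus $|\nabla F|\le C$ and $|\Delta F|\le C(1+|H|)$. Moreover, by \eqref{sub},
\[
u\,\partial_tF\le u\,\Delta F+K(1+r^2)u^2 .
\]
We combine this with \eqref{wJ} and $2ar|H|-|H|^2\le a^2r^2$ to obtain, almost everywhere,
\begin{equation}\label{step1}
\partial_t(u^2wJ)\le\Bigl(2uw\,\Delta F+(2K+a^2-a')(1+r^2)u^2w\Bigr)J .
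\end{equation}

Consider the locally Lipschitz vector field $Z=uw\nabla F$. Its divergence is
\begin{equation}\label{divZ}
\diver Z=uw\,\Delta F+w|\nabla u|^2+u\langle\nabla w,\nabla u\rangle .
\end{equation}
Since $|\nabla w|\le2arw$, it follows that
\[
2uw\,\Delta F\le2\diver Z-2w|\nabla u|^2+4ar\,uw|\nabla u|\le2\diver Z+2a^2r^2u^2w .
\]
By the choice of $a$, inequality \eqref{step1} therefore becomes
\begin{equation}\label{step2}
\partial_t(u^2wJ)\le2(\diver Z)J .
\end{equation}

We have $|Z|\le Cw$, and \eqref{divZ} gives $|\diver Z|\le C(1+r+|H|)w$. By \eqref{integrable}, both functions are integrable with respect to $d\mu_t\,dt$. In particular they belong to $L^1(\mu_t)$ for almost every $t$, and for these $t$ we have $\int_M\diver Z\,d\mu_t=0$ by \eqref{gaffney}.

We now integrate \eqref{step2}, first in time and then with respect to $\mu_0$. As $u=0$ at $t=0$, Fubini's theorem yields
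\[
\int_Mu^2w\,d\mu_t\le2\int_0^t\!\!\int_M\diver Z\,d\mu_s\,ds=0
\]
for every $t\le\tau$. Hence $u\equiv0$.
\end{proof}

\begin{rem}
The proof uses the completeness of $g_t$ only for almost every $t$. Assumption \eqref{gauss} cannot be omitted. To see this, take for $X$ a static complete minimal surface in the unit ball of $\R^3$, as in \cite{Nad}, and let $f=\phi(|x|^2+4t-1)$. Here $\phi$ is smooth, nondecreasing and bounded, is the identity on $[-1,1]$, and is constant on $[2,\infty)$. Then $f$ satisfies all the hypotheses. After a dilation we may assume $\sup|X|=1$, and then the conclusion fails at every $t>0$.
\end{rem}

\section{Proof of Theorems \ref{thmA}, \ref{thmB} and \ref{thmD}}\label{sec4}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $t_0$ be the largest time such that $X=Y$ on $M\times[0,t_0]$, and suppose that $t_0<T$. By Lemma \ref{lemArea}, the immersion $X_{t_0}=Y_{t_0}$ satisfies \eqref{gauss} with $a_0=1$. We apply Theorem \ref{thmMP}, starting at time $t_0$, to the function $f$ of Proposition \ref{propBarrier}. It gives $t_1>t_0$ such that
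\[
X_t(M)\subset\Sigma_t\qquad\text{for }t_0\le t\le t_1 .
\]
Hence $\varphi_t(p)=\pi(X(p,t),t)$ is smooth in $(p,t)$ and satisfies $X_t=Y_t\circ\varphi_t$ and $\varphi_{t_0}=\mathrm{id}$. Since $X_t$ is an immersion, $\varphi_t$ is a local diffeomorphism. The mean curvature vectors are therefore related by $H_X=H_Y\circ\varphi_t$. Differentiating $X_t=Y_t\circ\varphi_t$ in time and using \eqref{mcf} for both solutions, we find $dY_t(\partial_t\varphi_t)=0$. So $\varphi_t=\mathrm{id}$ on $[t_0,t_1]$, contrary to the choice of $t_0$.
\end{proof}

Theorem \ref{thmA} is the case in which $Y$ is a static affine subspace. Corollary \ref{corC} follows from Theorem \ref{thmB} and Lemma \ref{lemPersist}.

To treat curves we build a new ambient manifold in which the initial curve is embedded. Let $\gamma:\R\to\R^m$ be parametrized by arclength, with $|\gamma''|\le1$. Choose an orthonormal normal frame $\nu_1,\dots,\nu_{m-1}$ which is parallel for the normal connection, and set $k_j=\langle\gamma'',\nu_j\rangle$, so that $|k|\le1$. The map
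\[
E:\R\times\R^{m-1}\to\R^m,\qquad E(q,v)=\gamma(q)+\sum_jv_j\nu_j(q),
\]
pulls the Euclidean metric back to $(1-\langle k(q),v\rangle)^2dq^2+|dv|^2$.

Fix a smooth function $\chi:\R^{m-1}\to[0,1]$ which equals $1$ for $|v|\le\frac13$ and $0$ for $|v|\ge\frac12$. Let $\widehat N$ be $\R\times\R^{m-1}$ with the metric
\[
\psi^2dq^2+|dv|^2,\qquad\psi=1-\chi(v)\langle k(q),v\rangle\in\bigl[\tfrac12,\tfrac32\bigr].
\]
Then $\widehat N$ is complete, and $E$ is a local isometry on $\{|v|<\frac13\}$.

In the orthonormal frame $\psi^{-1}\partial_q,\partial_{v_j}$, the only curvature components which may be nonzero are, up to sign, the functions $\psi^{-1}\partial_{v_i}\partial_{v_j}\psi$. No derivative of $k$ appears, so the curvature is bounded in terms of $m$. The metric is uniformly equivalent to the Euclidean one, so the volume of unit balls is bounded below. By \cite{CGT}, these two bounds give a positive lower bound for the injectivity radius, depending only on $m$. Finally, $|v|$ is the distance to the axis $\{v=0\}$, which therefore has infinite normal injectivity radius.

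The point is that every complete solution starting from $\gamma$ lifts to $\widehat N$ for a definite time.

\begin{lemma}\label{lemLift}
There is a universal constant $\tau_0>0$ with the following property. Let $X:\R\times[0,T]\to\R^m$ be a complete solution with $X_0=\gamma$ and $T\le\tau_0$. Then $X=E\circ\widehat X$ for a smooth map $\widehat X:\R\times[0,T]\to\{|v|<\frac14\}$ with $\widehat X(p,0)=(p,0)$.
\end{lemma}

\begin{proof}
By dominated convergence we can choose $\tau_0$ so that
\begin{equation}\label{tau0}
\int_\R\exp\Bigl(-\frac1{\tau_0}\max\Bigl\{\frac18,\frac{|s|}2-\frac18\Bigr\}^2\Bigr)ds<\frac18 .
\end{equation}
We lift each trajectory by solving the ordinary differential equation
\[
\partial_t\widehat X=(dE_{\widehat X})^{-1}H(p,t),\qquad\widehat X(p,0)=(p,0),
\]
in $\{|v|<\frac13\}$. The solution depends smoothly on $p$, satisfies $E\circ\widehat X=X$, and has speed $|H|$. It can thus be continued as long as it stays in $\{|v|\le\frac14\}$. We must show that no lifted trajectory reaches $|v|=\frac14$.

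Suppose that one does. Since $g_T$ is complete, its initial parameter lies in a compact interval $I$ of $g_T$-length greater than $\frac18$. Let $t\le T$ be the first time at which a trajectory issuing from $I$ reaches $|v|=\frac14$, and let $z=(q_0,v_0)$ be the point which it reaches. The lift is defined on all of $I\times[0,t]$. Put
\[
P=\bigl\{p\in I:\ \dist(\widehat X(p,t),z)<\tfrac18\bigr\}.
\]
The distance from $(p,0)$ to $z$ is at least $\max\{\frac14,\frac12|p-q_0|\}$. Hence
\[
\ell(p,t)\ge\max\Bigl\{\frac18,\frac{|p-q_0|}{2}-\frac18\Bigr\}\qquad\text{for }p\in P .
\]
By \eqref{compress} and \eqref{tau0}, $\mu_t(P)<\frac18$.

The arc $\widehat X_t|_I$ passes through $z$. If it left the open ball of radius $\frac18$ about $z$, it would have length at least $\frac18$ inside that ball. So $P=I$ and $\mu_t(I)<\frac18$. But $\mu_t(I)\ge\mu_T(I)>\frac18$, a contradiction.
\end{proof}

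\begin{proof}[Proof of Theorem \ref{thmD}]
Passing to the universal cover and rescaling, we may assume that $M=\R$ and that the curvature of $Y$ is at most $1$. Parametrize $\gamma=X_0=Y_0$ by arclength. By Lemma \ref{lemLift}, both solutions lift to $\widehat N$ on $[0,\min\{\tau_0,T\}]$. The lifts take values in the region where $E$ is a local isometry. They are therefore complete solutions in $\widehat N$, both starting from the axis, and the lift of $Y$ has curvature at most $1$.

By Corollary \ref{corC}, the lifts coincide up to time $\min\{\tau_1,T\}$, where $\tau_1\in(0,\tau_0]$ depends only on $m$. The same is then true of $X$ and $Y$. If $\tau_1<T$ we repeat the argument from time $\tau_1$, and after finitely many steps we reach $T$.
\end{proof}

\section{Further remarks}\label{sec5}

The method of Section \ref{sec3} gives two more properties of complete solutions. Throughout this section we assume that
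\begin{equation}\label{subgauss}
\int_Me^{-ar^2}d\mu_0<\infty\qquad\text{for every }a>0,
\end{equation}
which holds, for instance, when the area of $X_0$ in ambient balls grows at most exponentially. First, the monotonicity formula of Huisken \cite{Hui} is valid without properness.

\begin{proposition}
Let $X:M\times[0,T]\to\R^m$ be a complete solution satisfying \eqref{subgauss}. Given $x_0\in\R^m$ and $t_0>0$, let $\Phi=(4\pi(t_0-t))^{-n/2}e^{-|x-x_0|^2/4(t_0-t)}$. If $0\le t_1<t_2\le T$ and $t_2<t_0$, then
\[
\int_M\Phi\,d\mu_{t_2}-\int_M\Phi\,d\mu_{t_1}=-\int_{t_1}^{t_2}\!\!\int_M\Bigl|H+\frac{(X-x_0)^\perp}{2(t_0-t)}\Bigr|^2\Phi\,d\mu_t\,dt,
\]
and all the integrals are finite.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lemWeight} with $a(t)=a_0/(1-2a_0t)$ and $a_0$ small. It shows that, for every $b>0$,
\[
\sup_{t\le T}\int_Me^{-br^2}d\mu_t+\int_0^T\!\!\int_M|H|^2e^{-br^2}d\mu_t\,dt<\infty .
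\]
Hence $|\nabla\Phi|$ and every term in Huisken's pointwise identity
\[
\frac{\partial_t(\Phi J)}{J}=-\Delta\Phi-\Bigl|H+\frac{(X-x_0)^\perp}{2(t_0-t)}\Bigr|^2\Phi
\]
are integrable on $M\times[t_1,t_2]$ with respect to $d\mu_t\,dt$. By \eqref{gaffney}, the Laplacian integrates to zero for almost every $t$.
\end{proof}

For curves, completeness implies that $X$ is proper as a map on $M\times[0,T]$. This is the uniform properness assumed in \cite{Pea,Baj}. No curvature bound is needed, even at the initial time.

\begin{proposition}
Let $X:\R\times[0,T]\to N$ be a complete solution satisfying \eqref{subgauss}. Then $X$ is a proper map.
\end{proposition}

\begin{proof}
Fix $R>0$. By \eqref{compress}, if $X(p,t)\in B_{R+1}(o)$ then
\[
J(p,t)\le\exp\Bigl(-\frac1T\max\bigl\{r(X_0(p))-R-1,\,0\bigr\}^2\Bigr).
\]
The right side is $\mu_0$-integrable by \eqref{subgauss}. So there is a compact interval $I$ such that, for every $t$, the part of $X_t|_{\R\setminus I}$ inside $B_{R+1}(o)$ has length less than $1$.

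Suppose that $X(p,t)\in B_R(o)$. The $g_t$-ball of radius $1$ about $p$ has length $2$ and is mapped into $B_{R+1}(o)$, so it meets $I$. Since $g_T\le g_t$, the point $p$ lies within $g_T$-distance $1$ of $I$. This is a compact set independent of $t$.
\end{proof}

\begin{rem}
Some condition on the competing solution is needed in Theorem \ref{thmD}. Bourni and Reiris \cite{BR} construct compact solutions of the curve shortening flow which emerge from noncompact plane curves with a cusp of finite area. Such a curve can have bounded curvature. Following the trajectories of its points gives a solution of \eqref{mcf} which has finite length for $t>0$, and so is incomplete.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AS} L.~Ambrosio and H.~M.~Soner, \emph{Level set approach to mean curvature flow in arbitrary codimension}, J. Differential Geom. \textbf{43} (1996), 693--737.

\bibitem{Baj} \v{Z}.~Bajuk, \emph{Area formula and uniqueness for non-compact curve shortening flow}, arXiv:2612.41310.

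\bibitem{BR} T.~Bourni and M.~Reiris, \emph{Compact curve shortening flow solutions out of non-compact curves}, preprint, 2023.

\bibitem{CGT} J.~Cheeger, M.~Gromov and M.~Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982), 15--53.

\bibitem{Chen} B.-L.~Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. \textbf{82} (2009), 363--382.

\bibitem{CY} B.-L.~Chen and L.~Yin, \emph{Uniqueness and pseudolocality theorems of the mean curvature flow}, Comm. Anal. Geom. \textbf{15} (2007), 435--490.

\bibitem{CZ} K.-S.~Chou and X.-P.~Zhu, \emph{Shortening complete plane curves}, J. Differential Geom. \textbf{50} (1998), 471--504.

\bibitem{DS} P.~Daskalopoulos and M.~S\'aez, \emph{Uniqueness of entire graphs evolving by mean curvature flow}, arXiv:2110.12026.

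\bibitem{EH} K.~Ecker and G.~Huisken, \emph{Interior estimates for hypersurfaces moving by mean curvature}, Invent. Math. \textbf{105} (1991), 547--569.

\bibitem{Gaf} M.~P.~Gaffney, \emph{A special Stokes's theorem for complete Riemannian manifolds}, Ann. of Math. \textbf{60} (1954), 140--145.

\bibitem{HP} S.~Huang and Z.~Peng, \emph{Pseudolocality and strong uniqueness for complete Ricci flows}, arXiv:2610.18364.

\bibitem{Hui} G.~Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. \textbf{31} (1990), 285--299.

\bibitem{Laux} T.~Laux, \emph{Distributional solutions to mean curvature flow}, arXiv:2108.08347.

\bibitem{LM} M.-C.~Lee and J.~M.~S.~Ma, \emph{Uniqueness theorems for non-compact mean curvature flow with possibly unbounded curvatures}, arXiv:1709.00253.

\bibitem{Ma} J.~M.~S.~Ma, \emph{Parabolic Omori--Yau maximum principle for mean curvature flow and some applications}, arXiv:1701.02004.

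\bibitem{Nad} N.~Nadirashvili, \emph{Hadamard's and Calabi--Yau's conjectures on negatively curved and minimal surfaces}, Invent. Math. \textbf{126} (1996), 457--465.

\bibitem{Pea} L.~T.~Peachey, \emph{Non-uniqueness of curve shortening flow}, arXiv:2205.03442.

\bibitem{Tam} L.-F.~Tam, \emph{Exhaustion functions on complete manifolds}, in: Recent advances in geometric analysis, Adv. Lect. Math. \textbf{11}, International Press, 2010, 211--215.

\bibitem{Top} P.~M.~Topping, \emph{Uniqueness of instantaneously complete Ricci flows}, Geom. Topol. \textbf{19} (2015), 1477--1492.

\end{thebibliography}

\end{document}
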